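# Convergence to Self-Similarity for the Planar Thin Film Equation with Navier Slip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large time behavior of droplets that spread on a two-dimensional substrate according to the thin film equation with Navier slip and zero contact angle. Every compactly supported energy-dissipating weak solution converges at an algebraic rate to the source-type solution of the same mass. No smallness, symmetry or connectedness is assumed. The proof is based on a new Lyapunov functional, a Fisher information taken relative to the whole family of source-type solutions.

## 1 Introduction

This paper concerns the thin film equation with quadratic mobility in the plane,
$$\partial_\tau u+\nabla\cdot(u^2\nabla\Delta u)=0\quad\text{in }(0,\infty)\times\mathbb R^2. \tag{1}$$
The unknown $u=u(\tau,y)\ge0$ is the height of a three-dimensional viscous droplet driven by surface tension. Among the mobilities $u^n$, the exponent $n=2$ is the one that Navier's slip condition produces for films thinner than the slip length. We consider complete wetting, so the slope of $u$ vanishes at the free boundary $\partial\{u>0\}$.

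For each mass $M>0$ there is a compactly supported radial self-similar solution
$$u_*(\tau,y)=R^{-2}v_*(y/R),\qquad R=(12\tau)^{1/8}, \tag{2}$$
which emanates from a Dirac mass [1, 7]. Such source-type solutions exist for all $0<n<3$ and are expected to attract every droplet of the same mass.

For the linear mobility $n=1$ this is well understood. Convergence is due to Carrillo and Toscani [4] in one dimension, see also [3], and to Matthes, McCann and Savaré [20] in all dimensions. Seis [21] developed a regularity theory near the self-similar solution, on which Seis and Winkler [22] built invariant manifolds and higher order asymptotics. These works use two features of $n=1$: the profile is explicit, and the rescaled equation is a Wasserstein gradient flow. Neither is available for (1), and there is no comparison principle to replace them.

For $n\ne1$, the supports are known to grow at the self-similar rate [8, 13]. There are one-dimensional studies of the linearization [2] and of the profile near its edge [10], and perturbative theories near traveling waves [9, 12]. The recent stability result [11] concerns linear mobility with gravity. We know of no published convergence theorem for large data and $n\neq1$. Here we prove one for the physical values of the dimension and the slip exponent.

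The source-type profiles of all masses foliate the half space above the substrate. They thus prescribe a slope at each position and height. We measure how far the gradient of $u^{2/3}$ deviates from this slope, and show that the resulting Fisher information decays exponentially in self-similar variables. The power $2/3$ is the one that makes traveling waves linear.

Several ingredients have predecessors. For $n=1$, the parameter of the foliation is the von Mises variable of [17, 21, 22], and the analogue of our functional is the relative energy of [3, 4, 20]. Comparison with a field of solutions goes back to Weierstrass. Dissipated weighted Dirichlet energies were found in one dimension by Laugesen [18]. Proving a dissipation inequality by adding divergences to the integrand is the method of Jüngel and Matthes [16], which Hilder and Jansen [15] recently applied to higher order functionals adapted to traveling waves.

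Weak solutions of (1) with compactly supported data in $H^1$ were constructed by Grün [14]. Their Hölder continuity was proved by Cornalba, Fischer and Maringová Kokavcová [5]. They are not known to be unique, and our results apply to each of them.

**Organization of the paper.** Section 2 presents the results on large time behavior. Section 3 introduces the Fisher information and states the two main theorems, from which these results are deduced in Section 4. Section 5 studies the profile. Section 6 contains the central pointwise inequality, and Section 7 integrates it along weak solutions. Two elementary computations are placed in the appendices.

## 2 Large time asymptotics for the thin film equation

By a *solution* we mean a function $u\ge0$, $u\not\equiv 0$, with the following properties on every compact time interval in $(0,\infty)$.

- **(S1)** $u$ is continuous, has bounded support, and is bounded in $H^1(\mathbb R^2)$.
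- **(S2)** On the open set $\{u>0\}$ we have $\nabla u^{2/3}\in L^6$, $\nabla u\otimes\nabla^2u\in L^2$ and $u\nabla\Delta u\in L^2$. Equation (1) holds in distributions with the flux $1_{\{u>0\}}u^2\nabla\Delta u$.

The mass $M$ of a solution is constant. For every compactly supported $0\le u_0\in H^1(\mathbb R^2)$ there is an *energy-dissipating weak solution* in the sense of [14], and all such solutions satisfy (S1) and (S2). Indeed, (S2) and the $H^1$ bound are part of their definition, and continuity is [5, Theorem 1]. Moreover, if $\operatorname{supp}u_0\subset B_{R_0}$, then $\operatorname{supp}u(\tau)\subset B_{R_0+C(M^2\tau)^{1/8}}$; see [13] and [6, Theorem 2.2].

With $R$ as in (2), the change of variables
$$x=y/R,\qquad t=\log R,\qquad v=R^2u \tag{3}$$
turns (1) into the confined equation
$$\partial_tv+\nabla\cdot\big(v(V-x)\big)=0,\qquad V=\tfrac23\,v\nabla\Delta v. \tag{4}$$
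The profile $v_*$ satisfies $V=x$ on its positivity set.

**Corollary 2.1 (Convergence).** *Let $u$ be a solution of mass $M$. Then*
$$\|u(\tau)-u_*(\tau)\|_{L^1(\mathbb R^2)}\lesssim\tau^{-1/128}\quad\text{for all }\tau\ge1.$$
*Moreover, $v(t)\to v_*$ exponentially fast in $L^p(\mathbb R^2)$ for every $1\le p<\infty$.*

The same method identifies the solution that starts from a point mass. For $n=1$ in one dimension, a result of this kind is in [19].

**Corollary 2.2 (Uniqueness of the source-type solution).** *Let $u$ be a solution with $\operatorname{supp}u(\tau)\subset B_{C\tau^{1/8}}$ for some $C$ and all small $\tau>0$. Then $u=u_*$. In particular, every solution of the form (2) is radial.*

For energy-dissipating weak solutions, the propagation estimate above shows that the hypothesis holds whenever the support shrinks to the origin as $\tau\to0$.

**Remark 2.3.** We do not claim that the exponent $1/128$ is optimal. Translations of $u_*$ show that it cannot exceed $1/8$. We prove nothing about convergence of the contact line, or about other mobilities and dimensions.

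## 3 New variables and main results

On $\{v>0\}$ we set
$$w=v^{2/3},\qquad p=\nabla w,\qquad H=\nabla^2w,\qquad P=w\Delta w+\tfrac34|p|^2 .$$
For a symmetric matrix $X$ let $\mathbb CX=\frac35X+\frac25(\operatorname{tr}X)I$. Appendix A shows that
$$V=w\nabla P-\tfrac w2\big(H+(\operatorname{tr}H)I\big)p-\tfrac14|p|^2p,\qquad v\nabla P=\nabla\cdot(vw\,\mathbb CH). \tag{5}$$

Let $r=|x|$, $e=x/r$, and let a dot denote $r\frac d{dr}$. To a decreasing radial function $W$ we associate
$$g=-\frac{W'}r,\quad \varepsilon=\frac{r^2g^3}4,\quad b=1-\varepsilon,\quad \kappa=Wg^2,\quad \nu=\frac{\dot g}g,\quad \beta=\frac b\kappa .$$
The following proposition contains all that we need to know about the profile.

**Proposition 3.1.** *There is a smooth radial function $W>0$ on $B_1$, vanishing on $\partial B_1$, such that $U=W^{3/2}$ satisfies $V=x$ in $B_1$. The function $g$ lies between two positive constants, and*
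$$0\le\varepsilon<1,\qquad 0\le\nu b\le\varepsilon,\qquad \tfrac54+\nu\le\beta\le\tfrac32(1+\nu). \tag{6}$$

Extended by zero, $U$ is $C^1$, so it is the profile of [7]. The functions $W_\lambda=\lambda^{4/3}W(\cdot/\lambda)$ and $U_\lambda=W_\lambda^{3/2}$ also satisfy $V=x$. The mass of $U_\lambda$ is $\lambda^4\int U$, and $v_*$ is the member of this family with mass $M$.

Since $\lambda\partial_\lambda W_\lambda=\frac43W_\lambda+gr^2>0$, each point $(x,w)\in\mathbb R^2\times(0,\infty)$ lies on the graph of exactly one $W_\lambda$, which we call its *leaf*. The parameter $\lambda=\lambda(x,w)$ is smooth, and
$$w\sim\lambda^{1/3}(\lambda-r),\qquad \partial_\lambda W_\lambda\sim\lambda^{1/3},\qquad g\sim\lambda^{-2/3},\qquad\lambda\sim r+w^{3/4}. \tag{7}$$
From now on, $g,\varepsilon,b,\kappa,\nu,\beta$ are functions of $(x,w)$, computed on the leaf through that point. The same goes for the values of $p,H,P$ on the leaf:
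$$p_*=-gx,\qquad H_*=-g(I+\nu\,e\otimes e),\qquad P_*=\frac{3\varepsilon-\kappa(2+\nu)}g. \tag{8}$$
For a given $v$, all these functions are evaluated at $(x,w(x))$. We define the *relative Fisher information*
$$\mathcal I(v)=\int_{\{v>0\}}v\,|q|^2\,dx,\qquad q=p-p_* .$$
It is finite if $v$ is bounded, compactly supported and in $H^1$. Our main result says that it is a Lyapunov functional.

**Theorem 3.2.** *Let $v$ be a solution of (4) and write $\mathcal I(t)=\mathcal I(v(t))$. For all $t_1<t_2$,*
$$\mathcal I(t_2)+\int_{t_1}^{t_2}\!\!\int v\,\max\Big\{\frac{|q|^2}8,\frac{g|q|^4}{672}\Big\}\,dx\,dt\le\mathcal I(t_1). \tag{9}$$
*In particular, $\mathcal I(t_2)\le e^{-(t_2-t_1)/8}\,\mathcal I(t_1)$.*

The second theorem shows that $\mathcal I$ controls the distance to equilibrium.

**Theorem 3.3.** *Let $0\le v\in H^1(\mathbb R^2)$ be continuous and compactly supported, with mass $M>0$. With constants depending only on $M$,*
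$$\|v-v_*\|_{L^1}^2\lesssim\mathcal I(v), \tag{10}$$
$$\|v^{7/6}\|_{H^1}^2\lesssim1+\mathcal I(v),\qquad \int v^{4/3}dx\lesssim(1+\mathcal I(v))^{1/7}. \tag{11}$$

## 4 From the Fisher information to large time asymptotics

**Proof of Corollary 2.1.** The two theorems give $\|v(t)-v_*\|_{L^1}\lesssim e^{-t/16}$, which is the first claim by (3). By (11) and the Sobolev embedding, $v(t)$ stays bounded in every $L^p$ with $p<\infty$. The second claim follows by interpolation. ∎

**Proof of Corollary 2.2.** For $t\le t_0$, the supports of $v(t)$ lie in a fixed ball. By (7) we have $1/g\lesssim r^{2/3}+v^{1/3}$. Hence (11) and the Cauchy–Schwarz inequality give
$$\mathcal I^2\le\int vg|q|^4\int \frac vg\lesssim(1+\mathcal I)^{1/7}\int vg|q|^4 .$$
Suppose that $\mathcal I(t_2)\ge1$ for some $t_2\le t_0$. By (9), for a small $c>0$ the function $F(t)=1+c\int_t^{t_2}\mathcal I^{13/7}$ satisfies $F\le\mathcal I$ for $t\le t_2$. Thus $-F'\ge cF^{13/7}$, and $F$ blows up backwards in finite time. This is impossible, since $\mathcal I$ is finite.

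Therefore $\mathcal I<1$ on $(-\infty,t_0]$. Letting $t_1\to-\infty$ in Theorem 3.2 gives $\mathcal I\equiv0$, and (10) gives $v\equiv v_*$. ∎

**Proof of Theorem 3.3.** *Step 1. Proof of (10).* By scaling we may assume $v_*=U_1$. Write $\lambda(x)=\lambda(x,w(x))$, with $\lambda(x)=|x|$ where $v=0$. Then $q=\partial_\lambda W_\lambda\nabla\lambda$ on $\{v>0\}$. Where $\lambda\le1$, we have $|x|\le1$ and $v\lesssim\lambda^2$. So (7) implies
$$\int v|\nabla\lambda|\lesssim\mathcal I^{1/2}\Big(\int v\lambda^{-2/3}\Big)^{1/2}\lesssim\mathcal I^{1/2}.$$

For $\ell>0$ let $\Omega_\ell=\{x\in B_\ell:\lambda(x)>\ell\}$ and
$$m_+(\ell)=\int_{\Omega_\ell}\partial_\ell U_\ell\,dx,\qquad m_-(\ell)=\int_{B_\ell\setminus\Omega_\ell}\partial_\ell U_\ell\,dx .$$
Then $m_++m_-=4M\ell^3$. Since $v$ and $U_1$ have the same mass, Fubini's theorem gives
$$\tfrac12\|v-U_1\|_{L^1}=\int_1^\infty m_+\,d\ell=\int_0^1m_-\,d\ell. \tag{12}$$

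By (7), we have $U_\ell\sim\ell^{1/2}(\ell-r)^{3/2}$ and $\partial_\ell U_\ell\sim\ell^{1/2}(\ell-r)^{1/2}$ in $B_\ell$. Lemma B.1, applied to $1_{\Omega_\ell}$ and rescaled, yields $\min\{m_+,m_-\}\lesssim\int_{B_\ell}U_\ell\,|D1_{\Omega_\ell}|$. On $\partial\Omega_\ell\cap B_\ell$ we have $v=U_\ell>0$. Thus the coarea formula on $\{v>0\}$ shows that
$$\int_0^\infty\min\{m_+,m_-\}\,d\ell\lesssim\int v|\nabla\lambda|\lesssim\mathcal I^{1/2}. \tag{13}$$

We need two more facts. First, the sets $B_\ell\setminus\Omega_\ell$ increase with $\ell$, so $m_-(\ell')\le C_0m_-(\ell)$ for $\ell'<\ell$. Second, $U_\ell<v$ on $\Omega_\ell$, so Hölder's inequality gives
$$m_+(\ell)\lesssim\ell^{1/3}\int_{\Omega_\ell}v^{1/3}\lesssim\ell^{5/3}.$$
Hence $m_+\le m_-$ for $\ell\ge L$, with $L$ a fixed constant.

Let $\delta=M/(4C_0)$. If $m_-\ge\delta$ on $(1,\infty)$, then $m_+\lesssim\min\{m_+,m_-\}$ there, and (10) follows from (12) and (13). Otherwise $m_-\le M/4$ on $(0,1)$, and so $m_-\le m_+$ on $(\frac12,1)$. In this case
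$$\int_0^1m_-\le(1+C_0)\int_{1/2}^1m_-=(1+C_0)\int_{1/2}^1\min\{m_+,m_-\},$$
and (10) follows again.

*Step 2. Proof of (11).* Let $G(x,w)=\int_0^ws^{3/2}g(x,s)\,ds$. By (6) we have $wg^2=\kappa\le1$, so $G\le w^2/2$. We also have $x\cdot\partial_xg\le0$, by Lemma 5.1 below. Integrating $\nabla\cdot\big(xG(x,w(x))\big)$ gives
$$-\int vg\,x\cdot p=\int(2G+x\cdot\partial_xG)\le\int v^{4/3}.$$
Since $|q|^2\ge|p|^2+2g\,x\cdot p$, it follows that $\int v|p|^2\le\mathcal I+2\int v^{4/3}$.

The embedding $\dot W^{1,1}\subset L^2$, applied to $v^{5/3}$, gives $\int v^{10/3}\lesssim M\int v|p|^2$. By Hölder's inequality, $\int v^{4/3}\lesssim(\int v|p|^2)^{1/7}$. As $v|p|^2=\frac{16}{49}|\nabla v^{7/6}|^2$, both claims follow. ∎

## 5 Theory for the self-similar profile

For a radial function $W$, the expressions (8) and (5) show that the equation $V=x$ is equivalent to
$$\nabla P=g^2\big(\beta+\tfrac32+\nu\big)x. \tag{14}$$
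Put $\sigma=2+\frac32\nu-\beta$ and $k=\nu b/\varepsilon$. The definitions give the first two of the following equations. Differentiating $P$ in (8) and comparing with (14) gives the third:
$$\dot\varepsilon=\varepsilon(2+3\nu),\qquad\dot\kappa=2\kappa\nu-4\varepsilon,\qquad\dot\nu=\frac{4\varepsilon}\kappa\sigma-\nu(2+\nu). \tag{15}$$
For $\beta_-=\beta-\frac54-\nu$ and $\beta_+=\beta-\frac32(1+\nu)$, these imply
$$\begin{aligned}
\dot k&=4\beta\sigma-\nu(2+3\nu)-4k(1+\nu),\\
\dot\beta_-&=\tfrac\varepsilon\kappa(8\beta_--\nu)-\nu\big(\tfrac12+\nu+2\beta_-\big),\\
\dot\beta_+&=\tfrac\varepsilon\kappa(1+3\nu+10\beta_+)-\nu\big(\tfrac32\nu+2\beta_+\big).
\end{aligned} \tag{16}$$

**Proof of Proposition 3.1.** For $\beta_0\in(1,2)$, solve the regular radial initial value problem for $U(\Delta U)'=\frac32r$ with $W(0)=1/\beta_0$ and $g(0)=1$. The solution is a smooth function of $r^2$ and depends continuously on $\beta_0$. We follow it as long as $W>0$, $g>0$ and $\varepsilon<1$. At the origin, $\beta=\beta_0$ and $\nu=0$, and (16) gives $k=\beta_0(2-\beta_0)\in(0,1)$.

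While $\beta_+\le0\le\beta_-$, we have $\sigma\ge\frac12$, and $k$ stays in $(0,1)$. Indeed, $\dot k=4\beta\sigma>0$ at $k=0$. At $k=1$ we have $\nu>0$, and therefore $\dot k\le(2+\frac32\nu)^2-4-6\nu-3\nu^2<0$.

In particular $\nu>0$ and $\varepsilon/\kappa\ge\nu\beta$ for $r>0$. By (16), $\dot\beta_-<0$ where $\beta_-=0$, and $\dot\beta_+>0$ where $\beta_+=0$. An orbit that touches one of these two faces therefore crosses it. Expanding (16) at $r=0$ shows that the orbits with $\beta_0=\frac54$ and $\beta_0=\frac32$ cross immediately.

Let $J_+$ be the set of $\beta_0$ for which $\beta_+>0$ at some radius $r_1\ge0$, with $\beta_->0$ on $[0,r_1]$. Let $J_-$ be the set for which $\beta_-<0$ at some $r_1\geq 0$, with $\beta_+<0$ on $[0,r_1]$. These sets are open and disjoint, and they contain $[\frac32,2)$ and $(1,\frac54]$ respectively. So some $\beta_0$ lies in neither, and its orbit satisfies (6) throughout.

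On this orbit, $g$ increases, and $\nu$ and $\beta$ are bounded while $\varepsilon$ stays away from $1$. So the solution continues until $\varepsilon\to1$. Since $\dot\varepsilon\ge2\varepsilon$, this happens at a finite radius. There $g=(4\varepsilon/r^2)^{1/3}$ has a finite limit, and $W=b/(\beta g^2)\to0$. Rescaling this radius to $1$ leaves (6) unchanged. ∎

We next compute derivatives across the leaves. Call a radial function $f(x,w)$ *of degree $d$* if $f(sx,s^{4/3}w)=s^df(x,w)$ for all $s>0$. Let $\dot f$ be its derivative along the leaf. Euler's relation and the chain rule give
$$\partial_wf=\frac{d\cdot f-\dot f}{\frac43w+gr^2},\qquad\nabla\big(f(x,w(x))\big)=\frac{\dot f}re+(\partial_wf)\,q. \tag{17}$$

Let $e^\perp$ be the unit vector obtained by rotating $e$ through a right angle. We write
$$vw\,\mathbb CH_*=\Sigma I+A\,e^\perp\otimes e^\perp,\qquad \Sigma=-vwg\big(\tfrac75+\nu\big),\qquad A=\tfrac35vwg\nu .$$
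The functions $g$, $b/g$, $P_*$, $\Sigma$, $A$ have degrees $-\frac23,\frac23,\frac23,\frac83,\frac83$. By scaling, any given point can be brought to one where
$$g=1,\qquad\text{so that}\qquad w=\kappa,\quad r^2=4\varepsilon,\quad p_*=-x. \tag{18}$$

**Lemma 5.1.** *Let $\xi=\kappa/(\kappa+3\varepsilon)$, $\zeta=\xi(1+\frac32\nu)$ and $\mu=\frac12\zeta(\beta-1)$. At a point satisfying (18),*
$$\begin{aligned}
&\kappa\,\partial_wg=-\tfrac12\zeta,\qquad x\cdot\partial_xg=-\tfrac23(1-\zeta),\qquad\partial_w(b/g)=\tfrac12+\tfrac34\nu+\mu,\\
&z:=\partial_wP_*+\beta+\tfrac32+\nu=\tfrac12+\xi\big(\beta+\tfrac\nu2\big),\\
&\omega:=\partial_wP_*-v^{-1}\partial_w\Sigma=\tfrac12+\tfrac{13}{10}\zeta,\\
&a:=v^{-1}\partial_wA=\tfrac35\big(\tfrac52\nu+\xi\nu-(1-\xi)\sigma\big).
\end{aligned}$$
*Moreover, with $\Lambda=\kappa(\frac a3-\frac\nu{10})$,*
$$0\le\zeta\le1,\quad 0\le\mu\le\tfrac14,\quad \tfrac12\le z\le\tfrac12+\tfrac32\zeta,\quad a\le\tfrac32\nu,\quad|\Lambda|\le\tfrac12\varepsilon b. \tag{19}$$

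**Proof.** The denominator in (17) equals $\frac43(\kappa+3\varepsilon)$. By (14) and (15),
$$\begin{gathered}
\dot w=-4\varepsilon,\qquad \dot g=\nu,\qquad (b/g)^{\cdot}=-\varepsilon(2+3\nu)-\nu b,\\
\dot P_*=4\varepsilon\big(\beta+\tfrac32+\nu\big),\qquad \dot A=\tfrac35v(4\varepsilon\sigma-10\varepsilon\nu-2\kappa\nu).
\end{gathered}$$
The second identity in (5), applied to the leaf, gives $\dot\Sigma=A+v\dot P_*$. Substituting these into (17) yields the formulas for the $w$-derivatives, and Euler's relation gives $x\cdot\partial_xg$.

By (6) we have $\varepsilon/\kappa\ge\nu\beta$ and $\frac12\le\sigma\le\frac34+\frac\nu2$. Hence $\zeta\le(1+\frac32\nu)/(1+3\nu\beta)\le1$. The bound $\mu\le\frac14$ then follows from $2\beta\le3+3\nu$, and so does the bound on $z$. The bound on $a$ is equivalent to $\kappa\nu\le3\varepsilon\sigma$, which holds since $\sigma\ge\frac12$.

Finally, $\kappa\nu\le b\nu/(1+\nu)\le\varepsilon b$, and $\xi\le b$. Therefore
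$$\Lambda\le\tfrac25\kappa\nu\le\tfrac25\varepsilon b,\qquad\Lambda\ge-\tfrac3{20}\kappa(1-\xi)=-\tfrac9{20}\varepsilon\xi\ge-\tfrac9{20}\varepsilon b .$$ ∎

## 6 The pointwise inequality

We write $p_1,q_1$ for components along $e$ and $p_2=q_2$ for the component along $e^\perp$. We also set
$$X=H-H_*,\qquad T=\operatorname{tr}X,\qquad \mathring X=X-\tfrac T2I,\qquad D=|p|^2-|p_*|^2,\qquad \tilde P=P-P_*=wT+\tfrac34D .$$
With $\theta=\partial_wp_*$, the chain rule reads $\partial_jq_i=X_{ij}-\theta_iq_j$.

The first variation of $\mathcal I$ is $-\frac43\tilde P$, see (27). The dissipation density is thus a multiple of $v(V-x)\cdot\nabla\tilde P$. We correct it by the divergence of the vector field $\Xi=vw\,(\mathbb CX)Y+\Gamma_1+\Gamma_2$, where
$$Y=x+\Big(\frac{|p|^2}4+\frac bg\Big)p,\qquad\Gamma_1=\tfrac14A\,p_2^2\,p,\qquad\Gamma_2=\tfrac14v\kappa\big((x\cdot q)q-|q|^2x\big).$$
The field $Y$ vanishes on the leaves. The fields $\Gamma_1$ and $\Gamma_2$ compensate for the anisotropy of $H_*$, which is unbounded at the contact line. All three are smooth in $(x,w,p)$ for $w>0$, because $A/r^2$ is smooth.

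**Proposition 6.1.** *Let $w>0$ belong to $H^3_{loc}$ on an open subset of $\mathbb R^2$. Then almost everywhere*
$$(V-x)\cdot\nabla\tilde P+\frac1v\nabla\cdot\Xi\ \ge\ \max\Big\{\frac3{32}|q|^2,\ \frac{g|q|^4}{896}\Big\}. \tag{20}$$

**Proof.** Both sides scale in the same way. So we may work at a point $x\neq0$ where (18) holds.

*Step 1. Removing the third derivatives.* By (14) and (17), we have $\nabla P_*=(\beta+\frac32+\nu)x+(\partial_wP_*)q$. Inserting this and (8) into the first identity of (5) gives
$$V-x=\kappa\nabla\tilde P-Y+\kappa E,\qquad E=zq-\tfrac\nu2p_2e^\perp-\tfrac12(X+TI)p .$$
The second identity of (5) holds both for $w$ and for the leaf. Subtracting the two and using (17) gives
$$v\nabla\tilde P=\nabla\cdot(vw\,\mathbb CX)-v\big(\omega q-ap_2e^\perp\big).$$
Since $|\nabla\tilde P|^2+E\cdot\nabla\tilde P\ge-\frac14|E|^2$, the left-hand side of (20) is at least
$$\mathcal L:=\kappa\,\mathbb CX:\nabla Y-\tfrac\kappa4|E|^2+\omega\,Y\cdot q-a\big(\tfrac{|p|^2}4+b\big)p_2^2+\tfrac1v\nabla\cdot(\Gamma_1+\Gamma_2). \tag{21}$$

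*Step 2. Expansion.* Let $Q=|q|^2-\frac32x\cdot q$. Since $q=p+x$, we have $D=Q-\frac12x\cdot q$ and $p\cdot q=Q+\frac12x\cdot q$. Also $Y=q+\frac14Dp$. Therefore
$$Y\cdot q=|q|^2-\tfrac\varepsilon4q_1^2+\tfrac14Q^2 .$$

By (17) and Lemma 5.1, $\nabla(b/g)=\mu q+(\frac12+\frac34\nu)p-\frac k4x$. With $H=X-I-\nu e\otimes e$ we obtain
$$\nabla Y=\big(\tfrac{|p|^2}4+b\big)X+\tfrac12p\otimes Xp-\tfrac D4I+\mu\,p\otimes q-\tfrac k4\,q\otimes x+\nu K .$$
Here $K=\frac14(3p\otimes p-|p|^2e\otimes e-2p_1\,p\otimes e)$, and
$$\mathbb CX:K=\tfrac35p_2\,e^\perp\!\cdot Xp+\tfrac1{20}p_2^2T .$$

For $\Gamma_1$ we use
$$\nabla A\cdot p=va|p|^2+\big(\tfrac83A-\tfrac43\kappa va\big)\frac{p_1}r,\qquad \nabla\cdot(p_2^2p)=p_2^2\operatorname{tr}H+2p_2\,e^\perp\!\cdot Hp-\frac{2p_1p_2^2}r .$$
For $\Gamma_2$ we use $\kappa\theta=\frac12\zeta x$ and $(v\kappa)^{\cdot}=-v(10\varepsilon-2\kappa\nu)$. The results are
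$$\begin{aligned}
\tfrac1v\nabla\cdot\Gamma_1&=\tfrac a4|p|^2p_2^2-\Lambda\tfrac{p_1}rp_2^2+\tfrac3{20}\kappa\nu\big(2p_2\,e^\perp\!\cdot Xp+p_2^2T-(4+\nu)p_2^2\big),\\
\tfrac1v\nabla\cdot\Gamma_2&=\tfrac\kappa4\big((x\cdot q)T-x\cdot Xq-|q|^2\big)+\big(\tfrac52\varepsilon-\tfrac12\kappa\nu-\tfrac12\varepsilon\zeta\big)p_2^2 .
\end{aligned}$$

Sorting (21) by degree in $X$ gives $\mathcal L=\kappa\mathcal L_2+\kappa\mathcal L_1+\mathcal L_0$, where
$$\begin{aligned}
\mathcal L_2={}&\big(\tfrac{|p|^2}4+b\big)\mathbb CX:X+\tfrac12(\mathbb CX)p\cdot Xp-\tfrac1{16}|(X+TI)p|^2,\\
\mathcal L_1={}&f\cdot Xp+\tfrac3{40}\nu p_2^2\,T+f_0T-\big(\tfrac14+\tfrac{3k}{20}\big)\,x\cdot\mathring Xq,\\
\mathcal L_0={}&\omega\big(|q|^2-\tfrac\varepsilon4q_1^2+\tfrac14Q^2\big)-\tfrac\kappa4(1+z^2)|q|^2-\Lambda\tfrac{p_1}rp_2^2\\
&+\Big[\tfrac52\varepsilon-\tfrac12\varepsilon\zeta-ab-\kappa\nu\big(\tfrac{11}{10}+\tfrac{17}{80}\nu-\tfrac z4\big)\Big]p_2^2 .
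\end{aligned}$$
The coefficients in $\mathcal L_1$ are
$$f=\alpha_1q+\tfrac{31}{40}\nu p_2e^\perp,\qquad f_0=\big(\alpha_2-\tfrac7{20}\big)Q+\alpha_3\,x\cdot q,$$
$$\alpha_1=\tfrac35\mu+\tfrac z4,\qquad\alpha_2=\tfrac25\mu+\tfrac z4,\qquad\alpha_3=\tfrac12\alpha_2+\tfrac18+\tfrac7{40}(1-k).$$

*Step 3. Removing the second derivatives.* In an orthonormal frame whose first vector is parallel to $p$,
$$\mathcal L_2=b\,\mathbb CX:X+|p|^2\Big(\tfrac{17}{40}X_{11}^2+\tfrac{43}{80}X_{12}^2+\tfrac9{80}X_{22}^2+\tfrac3{40}T^2\Big).$$
Consequently,
$$\mathcal L_2\ge\tfrac25|Xp|^2+\tfrac3{40}|p|^2T^2+\tfrac7{10}bT^2+\tfrac35b|\mathring X|^2 .$$
We pair these four terms, in order, with the four terms of $\mathcal L_1$ and complete the squares. Using $\kappa/b\le\frac45$, $p_2^2\le|p|^2$ and $|x\cdot\mathring Xq|^2\le2\varepsilon|\mathring X|^2|q|^2$, we find
$$\kappa(\mathcal L_2+\mathcal L_1)\ge-\tfrac58\kappa|f|^2-\tfrac3{160}\kappa\nu^2p_2^2-\tfrac27f_0^2-\tfrac23\varepsilon\big(\tfrac14+\tfrac{3k}{20}\big)^2|q|^2. \tag{22}$$
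By (19), we have $\frac18\le\alpha_2\le\frac35$ and $\alpha_1\le\frac3{20}+\frac z4$. Since $(s+t)^2\le6s^2+\frac65t^2$, it follows that
$$\tfrac27f_0^2\le\tfrac3{28}Q^2+\tfrac{48}{35}\varepsilon\alpha_3^2q_1^2,\qquad\tfrac58|f|^2\le\tfrac58\alpha_1^2|q|^2+\nu\big(\tfrac3{20}+\tfrac z4+\tfrac25\nu\big)p_2^2. \tag{23}$$

*Step 4. The cubic term.* With $s=p_1+r/4$ we have $Q=p_2^2+s^2-\frac9{16}r^2$. Hence $s^2p_2^2\le\frac14Q^2+\frac9{16}r^2p_2^2$. Moreover, $r|p_1|\le\frac34r^2+\frac12s^2$, and $|\Lambda|\le\frac18r^2b$ by (19). Therefore
$$\Big|\Lambda\frac{p_1}rp_2^2\Big|\le\frac b8\Big(\frac18Q^2+\frac{33}{32}r^2p_2^2\Big)\le\frac1{64}Q^2+\frac{33}{256}p_2^2, \tag{24}$$
where the last step uses $br^2=4\varepsilon b\le1$.

*Step 5. Conclusion.* In $\mathcal L_0$, (22) and (23), the multiples of $-\kappa\nu p_2^2$ have total coefficient at most $\frac54+\nu\le\beta$. Since $\kappa\nu\beta=\nu b\le\varepsilon$ and $ab\le\frac32\varepsilon$, these terms and $-abp_2^2$ are absorbed by $\frac52\varepsilon p_2^2$. Put $c=\frac14(1+z^2)+\frac58\alpha_1^2$. Then (22)–(24) give
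$$\mathcal L\ge\big(\tfrac\omega4-\tfrac3{28}-\tfrac1{64}\big)Q^2+c_1q_1^2+c_2q_2^2,$$
with
$$\begin{aligned}
c_1&=\omega\big(1-\tfrac\varepsilon4\big)-\kappa c-\varepsilon\Big[\tfrac{48}{35}\alpha_3^2+\tfrac23\big(\tfrac14+\tfrac{3k}{20}\big)^2\Big],\\
c_2&=\omega-\kappa c-\tfrac23\varepsilon\big(\tfrac14+\tfrac{3k}{20}\big)^2-\tfrac12\varepsilon\zeta-\tfrac{33}{256}.
\end{aligned}$$
As $\omega\ge\frac12$, the coefficient of $Q^2$ is at least $\frac1{448}$.

By (19), we have $c\le0.36+1.16\,\zeta$. We also have $\kappa\le0.8\,b$ and $\kappa\le\zeta(\kappa+3\varepsilon)\le\zeta(0.8\,b+3\varepsilon)$. Splitting $0.36\,\kappa=0.15\,\kappa+0.21\,\kappa$ gives
$$\kappa c\le\tfrac b8+\zeta(1.1\,b+0.63\,\varepsilon).$$
On the other hand, $\omega(1-\frac\varepsilon4)=\frac38+\frac b8+\zeta(1.3\,b+0.975\,\varepsilon)$. Hence
$$\omega\big(1-\tfrac\varepsilon4\big)-\kappa c\ge\tfrac38+0.34\,\varepsilon\zeta. \tag{25}$$

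Next, $0\le\alpha_3\le0.2375+0.1875\,\zeta+0.175(1-k)$. With this upper bound inserted, the square bracket in $c_1$ is convex in $k\in[0,1]$. Its values at $k=0$ and $k=1$ are at most $0.276+0.27\,\zeta$. Thus $c_1\ge0.099>\frac3{32}$.

Finally, $\frac\varepsilon4\omega=\frac\varepsilon8+0.325\,\varepsilon\zeta$ and $\frac23(\frac14+\frac{3k}{20})^2\le\frac18$. So (25) gives $c_2\ge\frac38-\frac{33}{256}>\frac3{32}$. We have shown that
$$\mathcal L\ge\tfrac3{32}|q|^2+\tfrac1{448}Q^2 .$$
Since $r<2$, we have $|q|^4\le2Q^2+18|q|^2$, and (20) follows. ∎

## 7 The truncated functional

To integrate (20) along weak solutions, we cut off the functional at small heights.

**Proof of Theorem 3.2.** We work on $[t_1,t_2]$, where $v$ is bounded and compactly supported. By (S2), the functions $V$ and
$$N=1+|p|^3+w|p||H|$$
belong to $L^2(\{v>0\})$. By interior elliptic regularity, $v$ is locally in $L^2_tH^3_x$ on the open set $\{v>0\}$. By the Gagliardo–Nirenberg inequality, $\nabla^2v$ is locally in $L^3$ there.

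According to (6), (7) and Lemma 5.1, the functions $p_*$, $P_*$, $wH_*$, $w\theta$, $b/g$ and $A/v$ are bounded on bounded sets of $(x,w)$. Consequently,
$$|p||\tilde P|+|p||D|+w|\nabla D|\lesssim N,\qquad|p||\Xi|\lesssim vN^2. \tag{26}$$

Let $\eta$ be smooth and nondecreasing, with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. Set $\eta_\delta=\eta(w/\delta)$ and $\mathcal I_\delta=\int\eta_\delta\,v|q|^2$. From $\nabla\cdot q=T-\theta\cdot q$ and $2p\cdot q-|q|^2=D$, we find that the first variation of $\mathcal I_\delta$ with respect to $v$ is
$$-\tfrac43\tilde P_\delta,\qquad\tilde P_\delta=\eta_\delta\tilde P+\tfrac12\,w\,(\partial_w\eta_\delta)\,D. \tag{27}$$

We claim that
$$\mathcal I_\delta(t_2)-\mathcal I_\delta(t_1)=-\frac43\int_{t_1}^{t_2}\!\!\int v(V-x)\cdot\nabla\tilde P_\delta\,dx\,dt. \tag{28}$$
To see this, mollify (4) in space. The identity holds for the mollified function, with the mollified flux in place of $v(V-x)$. As $v$ is continuous, all integrands are supported in a fixed compact subset of $\{v>0\}$ once the mollification scale is small. On that set, $\nabla\tilde P_\delta$ is a combination of $\nabla^3v$, $\nabla^2v\otimes\nabla v$, $(\nabla v)^{\otimes3}$ and lower order terms, with coefficients continuous in $(x,v)$. Each of these converges in $L^2$, and so does the flux. The left-hand side converges because $v(t_1),v(t_2)\in H^1$. This proves (28).

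The functions $\nabla\tilde P_\delta-\eta_\delta\nabla\tilde P$ and $\nabla\eta_\delta$ are supported in $\{\delta\le w\le2\delta\}$. By (26) and $v=w^{3/2}$,
$$v|V-x|\,\big|\nabla\tilde P_\delta-\eta_\delta\nabla\tilde P\big|+|\nabla\eta_\delta||\Xi|\lesssim\delta^{1/2}\big(|V-x|\,N+N^2\big).$$
The bracket on the right is integrable over $\{v>0\}$.

For almost every $t$, we multiply (20) by $\eta_\delta v$ and integrate the divergence by parts. Together with (28), this gives
$$\mathcal I_\delta(t_2)+\int_{t_1}^{t_2}\!\!\int\eta_\delta\,v\max\Big\{\frac{|q|^2}8,\frac{g|q|^4}{672}\Big\}\,dx\,dt\le\mathcal I_\delta(t_1)+O(\delta^{1/2}).$$
Monotone convergence as $\delta\to0$ proves (9).

In particular, $\mathcal I$ is nonincreasing and $(1+s/8)\,\mathcal I(t+s)\le\mathcal I(t)$ for all $s>0$. Iterating this and letting $s\to0$ gives the exponential decay. ∎

## Appendices

### A Derivation of the identities (5)

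From $v=w^{3/2}$ we get $\Delta v=\frac32w^{-1/2}(P-\frac14|p|^2)$. Therefore
$$V=w^{3/2}\nabla\Big(w^{-1/2}\big(P-\tfrac14|p|^2\big)\Big)=w\nabla P-\tfrac w2Hp-\tfrac12\big(w\Delta w+\tfrac12|p|^2\big)p,$$
which is the first identity. For the second, both $w^{3/2}\nabla P$ and $\nabla\cdot(w^{5/2}\mathbb CH)$ equal
$$w^{5/2}\nabla\Delta w+w^{3/2}\big((\Delta w)\,p+\tfrac32Hp\big).$$

### B A weighted Poincaré inequality

**Lemma B.1.** *For $f\in BV_{loc}(B_1)$,*
$$\inf_{c\in\mathbb R}\int_{B_1}(1-r)^{1/2}|f-c|\,dx\lesssim\int_{B_1}(1-r)^{3/2}|Df| .$$

**Proof.** By approximation, we may assume that $f$ is smooth. Let $c$ be its mean over $B_{1/2}$. The Poincaré and trace inequalities control $f-c$ in $L^1(B_{1/2})$ and in $L^1(\partial B_{1/2})$. Along each ray, Fubini's theorem gives
$$\int_{1/2}^1(1-r)^{1/2}\big|f(r)-f(\tfrac12)\big|\,dr\le\tfrac23\int_{1/2}^1(1-r)^{3/2}|\partial_rf|\,dr .$$
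Integration over the angle completes the proof. ∎
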